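\documentclass[10pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\CP{\mathbb C P}
\def\sm{\setminus}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\lk}{lk}
\newtheorem{thm}{Theorem}
\newtheorem{question}[thm]{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Torus knots slice in $\CP^2$]{Torus knots that are slice in the complex projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A knot is slice in $\CP^2$ if it bounds a smooth disk in $\CP^2$ with an open ball removed. We determine all torus knots, of either chirality, with this property, together with all degrees of their disks. In particular, a positive integral surgery on a positive torus knot bounds a rational homology ball if and only if its trace embeds in the standard $\CP^2$. This answers a question of Aceto, Golla, Larson and Lecuona.
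\end{abstract}

\maketitle

\section{Slice knots and singular spheres}

Let $K$ be a knot in $S^3=\partial(\CP^2\sm\Int B^4)$. It is \emph{slice in $\CP^2$} if it bounds a smoothly embedded disk in $\CP^2\sm\Int B^4$. Such a disk represents $d$ times a generator of the relative second homology group, and $d\ge0$ is its \emph{degree}. Adding a cone in $B^4$ turns the disk into a sphere with one singular point, a smooth counterpart of a rational plane curve with one cusp.

Every knot is slice in $S^2\times S^2$. Yasuhara~\cite{Y1,Y2} showed that this fails in $\CP^2$, his first example being the torus knot $T(2,15)$. Torus knots in $\CP^2$ have since been studied in~\cite{AN,Pi,MMRS}, and those that come from complex curves are classified in~\cite{FLMN}. In this paper we find all torus knots that are slice in $\CP^2$.

The answer involves three sequences $(x_k)$: the Fibonacci numbers $F_k$, the numbers $F_{2k-1}$, and the Pell numbers $P_k$. Here $F_0=P_0=0$, $F_1=P_1=1$ and $P_{k+1}=2P_k+P_{k-1}$. Let $2\le p<q$ be coprime. We call the triple $(p,q;d)$ \emph{admissible} if it has one of the forms below, where $r,k,s$ are positive integers, $s$ is odd, and $(x_k)$ is one of the three sequences.
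\begin{itemize}
\item[(a)] $(r,r+1;r)$, $(r,r+1;r+1)$ or $(r,4r\pm1;2r)$;
\item[(b)] $(3,22;8)$ or $(6,43;16)$;
\item[(c)] $(x_{k-1},x_{k+1};x_k)$;
\item[(d)] $(s,s+2;s+1)$;
\item[(e)] $(P_{2k-1}+P_{2k},\,P_{2k+1}+P_{2k+2};\,P_{2k}+P_{2k+1})$;
\item[(f)] $(a^2,b^2;ab)$, where $(a,b)=(r,r+1)$ or $(x_k,x_{k+1})$;
\item[(g)] $(a^2,b^2;ab)$, where $(a,b)=(2s,4s+\eta)$ or $(4s+\eta,8s+4\eta)$, and $\eta=\pm1$;
\item[(h)] $(81,196;126)$ or $(121,196;154)$.
\end{itemize}

\begin{thm}\label{thm:main}
A nontrivial torus knot $K$ bounds a smooth disk of degree $d$ in $\CP^2\sm\Int B^4$ if and only if either $K=T(2,3)$ and $d=0$, or $K=T(p,-q)$ and $(p,q;d)$ is admissible.
\end{thm}

The list is due to Aceto, Golla, Larson and Lecuona~\cite{AGLL}. Building on work of Lisca~\cite{Li1,Li2}, they proved that it describes the positive integral surgeries $S^3_n(T(p,q))$ that bound rational homology balls. Gluing their balls to the surgery traces $X_n(T(p,q))$ produces manifolds homotopy equivalent to $\CP^2$. They asked whether all these traces embed in $\CP^2$ itself, and expected that they do~\cite[Section 1.1]{AGLL}. Most of our work goes into answering this question.

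\begin{thm}\label{thm:trace}
Let $2\le p<q$ be coprime and let $n$ be a positive integer. Then $S^3_n(T(p,q))$ bounds a smooth rational homology ball if and only if $X_n(T(p,q))$ embeds smoothly in $\CP^2$.
\end{thm}

Some of the embeddings were known. Case (a) is treated in~\cite{AGLL}. Complex curves give (b)~\cite{Or}, as well as (c) and (f) for the sequence $F_{2k-1}$; see~\cite{FLMN}. The twisted unknots of Goda, Hayashi and Song~\cite{GHS} and of Lee~\cite{Lee} give (d) and the Fibonacci members of (c). Closely related embeddings of rational balls appear in~\cite{Ow,LP,EMPR,GO}, and we use the handle slides along parallel tori that underlie the horizontal decompositions of Lisca and Parma~\cite{LP}. We quote the embeddings for (b) and construct all the others.

Our obstructions use only the homology of $\CP^2$. Consequently, no exotic $\CP^2$ can be detected by finding an additional slice torus knot in it.

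\begin{thm}\label{thm:exotic}
Let $M$ be a closed, oriented, smooth four-manifold with the integral homology and intersection form of $\CP^2$. A torus knot that bounds a smooth disk of degree $d$ in $M\sm\Int B^4$ also bounds one in $\CP^2\sm\Int B^4$.
\end{thm}

Our constructions do not settle the following.

\begin{question}
Does Theorem~\ref{thm:trace} hold for all algebraic knots?
\end{question}

\section{Overview and notation}

Manifolds and embeddings are smooth, and embeddings of four-manifolds preserve orientation. The knot $T(2,3)$ is right-handed and has signature $-2$.

\subsection{Traces}
The trace $X_n(K)$ is obtained by attaching a two-handle to $B^4$ along $K$ with framing $n$. Its boundary is $S^3_n(K)$. If the mirror of $K$ bounds a disk of degree $d$ in $\CP^2\sm\Int B^4$, then the union of $B^4$ with a neighborhood of the disk is $X_{d^2}(K)$. Conversely, the core of the two-handle of an embedded $X_{d^2}(K)$ is such a disk. We say that $(K,d)$ is \emph{realized} if $X_{d^2}(K)$ embeds in $\CP^2$, and that $(p,q;d)$ is realized if $(T(p,q),d)$ is.

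We rely on the following classification.

\begin{theorem}[{\cite[Theorem 1.1]{AGLL}}]\label{thm:agll}
For coprime $2\le p<q$ and an integer $n>0$, the manifold $S^3_n(T(p,q))$ bounds a rational homology ball if and only if $n=d^2$ with $(p,q;d)$ admissible.
\end{theorem}

We have regrouped the eighteen families of~\cite{AGLL}. Their sequences are $R_k=P_{2k-1}+P_{2k}$, $S_k=P_{2k-1}$ and $T_k=P_{2k}/2$, and the labels correspond as follows.
\[
\begin{array}{c|c|c|c|c|c|c|c}
\text{(a)}&\text{(b)}&\text{(c)}&\text{(d)}&\text{(e)}&\text{(f)}&\text{(g)}&\text{(h)}\\ \hline
\text{1--3}&5&\text{15--18}&14&4&\text{6, 9--12}&\text{7, 8}&13
\end{array}
\]
Section~\ref{sec:obs} handles degree zero and the opposite chirality, which Theorem~\ref{thm:agll} does not cover. Sections~\ref{sec:tools}--\ref{sec:spor} realize the admissible triples.

\subsection{Curves on the Heegaard torus}
Write $S^3=V_-\cup(\T\times I)\cup V_+$, where $\T=\R^2/\Z^2$. The lower solid torus $V_-$ has meridian $(0,1)$, the upper solid torus $V_+$ has meridian $(1,0)$, and their cores have linking number $1$. A primitive class $(a,b)$ is represented by a curve on a level torus. This curve is $T(a,b)$, and the torus gives it the framing $ab$.

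For $z,v\in\Z^2$ put $z\times v=z_1v_2-z_2v_1$. If a knot $J$ of class $z$ lies between curves $v^{\rm bot}$ and $v^{\rm top}$ of class $v$, then
\begin{equation}\label{eq:lk}
\lk(J,v^{\rm top})=z_1v_2,\qquad \lk(J,v^{\rm top})-\lk(J,v^{\rm bot})=z\times v .
\end{equation}

\section{The complement of a trace and its boundary}\label{sec:obs}

Throughout this section $M$ is as in Theorem~\ref{thm:exotic}. As for cuspidal curves~\cite{BL}, obstructions come from the complement of a neighborhood of the singular sphere. Suppose $X=X_{d^2}(K)\subset M$ with $d>0$. The restriction $H^2(M)\to H^2(X)$ is multiplication by $\pm d$, and $H_i(M\sm\Int X)\cong H^{4-i}(M,X)$. Hence $M\sm\Int X$ is a rational homology ball, and it is an integral homology ball when $d=1$.

\subsection{Degree one}
Suppose a Seifert homology sphere bounds a negative definite star-shaped plumbing of rank $b$. The Wu class $w$ is the unique characteristic class that is a sum of distinct vertices, and the Neumann--Siebenmann invariant is $\bar\mu=(-b-w^2)/8$. By~\cite{DM}, $-2\bar\mu$ is the involutive correction term $\underline d$, which is a homology cobordism invariant~\cite{HM}. Thus $\bar\mu=0$ if the manifold bounds a homology ball.

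\begin{lemma}\label{lem:mubar}
For coprime $2\le p<q$, the manifold $S^3_{-1}(T(p,q))$ does not bound an integral homology ball.
\end{lemma}

\begin{proof}
View $X_{-1}(T(p,q))$ as a neighborhood of a sphere of square $-1$ with the singularity $x^p=y^q$. Its minimal embedded resolution is a star-shaped plumbing. The second homology has an orthogonal basis $e_0,e_1,\dots,e_N$ of classes of square $-1$. The vertices are $e_0-\sum m_ie_i$, where the $m_i$ are the multiplicities, and the classes $E_i=e_i-\sum_j e_j$, where $j>i$ runs over the centers of blow-up lying on the $i$th exceptional curve.

If $\bar\mu=0$, every coordinate of $w$ is $\pm1$. The coordinate of $e_0$ shows that $w=e_0-\sum m_ie_i+\sum c_iE_i$ with $c_i\in\{0,1\}$. The coordinate of $e_1$ is $c_1-p$, so $p=2$ and $c_1=1$. That of $e_2$ is $c_2-1-m_2$, so $m_2=c_2=1$ and hence $q=3$. The third center then lies on both earlier exceptional curves, and the coordinate of $e_3$ is $c_3-3$. This is a contradiction.
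\end{proof}

\subsection{All degrees}

\begin{proposition}\label{prop:obs}
If a nontrivial torus knot $K$ bounds a disk of degree $d$ in $M\sm\Int B^4$, then $K$ and $d$ are as in Theorem~\ref{thm:main}.
\end{proposition}

\begin{proof}
For even $d$, the inequality of Viro and Gilmer~\cite{Gi} reads
\begin{equation}\label{eq:sig}
\bigl|\,d^2/2-1-\sigma(K)\bigr|\le1 .
\end{equation}
A nontrivial positive knot has $\sigma\le-2$, with equality only in genus one~\cite{PT}. So $d=0$ forces $K=T(2,3)$.

Let $d>0$. If $K=T(p,-q)$, then $S^3_{d^2}(T(p,q))$ bounds a rational ball and Theorem~\ref{thm:agll} applies. If $K=T(p,q)$, then $Y=S^3_{d^2}(T(p,-q))$ bounds a rational ball, so at least $d$ of its Heegaard Floer correction terms vanish~\cite{OS}. The invariants $V_i$, $i\ge0$, of a negative torus knot are zero. By~\cite{NW} the correction terms of $Y$ are therefore
\[
\frac{(d^2-2i)^2-d^2}{4d^2},\qquad 0\le i<d^2 .
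\]
At most two of these vanish, so $d\le2$, as observed in~\cite{AG,AGLL}. Now \eqref{eq:sig} excludes $d=2$, and Lemma~\ref{lem:mubar} excludes $d=1$.
\end{proof}

\section{Operations on embedded traces}\label{sec:tools}

\subsection{Two standard constructions}

\begin{lemma}\label{lem:twist}
Let $\lambda$ be an unknot disjoint from $K$, with $|\lk(K,\lambda)|=d$. If $K$ becomes a slice knot in $S^3_1(\lambda)=S^3$, then $(K,d)$ is realized. In particular, this holds if adding a left-handed full twist along a spanning disk of $\lambda$ makes $K$ slice.
\end{lemma}

\begin{proof}
Write $\CP^2=X_1(\lambda)\cup B^4$. Extend $K$ from the boundary of the zero-handle across the surgery cobordism as a product, and cap it with a slice disk. The resulting singular sphere has intersection number $\pm d$ with the generator given by $\lambda$.
\end{proof}

\begin{lemma}[\cite{AGLL}]\label{lem:a}
The triples {\rm(a)} are realized.
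\end{lemma}

\begin{proof}
Let $U$ be the unknot. The link $T(r,nr)$ bounds $r$ parallel cores of the two-handle of $X_n(U)$. Joining them by $r-1$ bands gives a disk with boundary $T(r,nr\pm1)$. For $n=1$ and $n=4$, the manifold $X_n(U)$ is a neighborhood of a line and of a conic, respectively.
\end{proof}

\subsection{Solid torus surgeries}

\begin{lemma}\label{lem:solid}
Let $J$ be a knot of winding number $w>0$ in an unknotted solid torus $V\subset S^3$. Use the longitude and meridian of $V$ as coordinates on $\partial V$, and let $V'$ be the result of $f$--surgery on $J$ in $V$, where $f\in\Z$. Then $(w^2,f)$ is null-homologous in $V'$. If $V'$ is a solid torus and $\gcd(f,w)=1$, then $X_{fw^2}(T(w^2,f))$ embeds in $X_f(J)$.
\end{lemma}

\begin{proof}
The group $H_1(V\sm J)$ is generated by the longitude $\ell$ of $V$ and the meridian $\mu$ of $J$. The meridian of $V$ is $w\mu$ and surgery kills $w\ell+f\mu$, which proves the first claim. Under the further hypotheses the curve $(w^2,f)$ bounds a meridian disk of $V'\subset\partial X_f(J)$. This disk induces the surface framing $fw^2$. A slightly smaller zero-handle together with a neighborhood of the disk, extended to it as a product, is the required trace.
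\end{proof}

\subsection{Moving one handle past another}
The next lemma is the usual Hurwitz move when the classes are primitive; compare~\cite{LP}. We need it for classes of divisibility two as well.

\begin{definition}
Let $u=(a,b)$ be primitive and $\varepsilon=\pm1$. The knot $J(u,\varepsilon)\subset\T\times I$ is a level curve of class $u$. The knot $J(2u,\varepsilon)$ is its $(2,2ab+\varepsilon)$--cable, that is, two parallel copies joined by one crossing of sign $\varepsilon$. In both cases $J(z,\varepsilon)$ is given the framing $z_1z_2+\varepsilon$.
\end{definition}

These framed knots are determined by the level curve and its surface framing. Also $J(-z,\varepsilon)=J(z,\varepsilon)$.

\begin{lemma}\label{lem:pass}
Surgery on $J(z,\varepsilon)$ turns $\T\times I$ into a product, in which the class $v$ on the top corresponds to
\[
\psi(v)=v-\varepsilon\,(z\times v)\,z
\]
on the bottom. Hence the link with $J(z,\varepsilon)$ below $J(z',\varepsilon')$ and the link with $J(\psi(z'),\varepsilon')$ below $J(z,\varepsilon)$ define the same two-handlebody.
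\end{lemma}

\begin{proof}
Write $z=ku$ with $k\in\{1,2\}$. The surgery is equivalent to $\varepsilon/k^2$--surgery on $u$ relative to the surface framing. For $k=2$ this is Gordon's result~\cite{Go} that $(2c\pm1)$--surgery on a $(2,c)$--cable is $(2c\pm1)/4$--surgery on the companion. So the surgery cuts along a level torus and reglues by a power of a Dehn twist, and the result is a product.

Let $\mu$ be the meridian of $J(z,\varepsilon)$. By \eqref{eq:lk}, $v^{\rm top}=v^{\rm bot}+(z\times v)\mu$ in the homology of its complement. Surgery imposes $z+\varepsilon\mu=0$, which gives $\psi$. Finally, attach the handle along $J(z,\varepsilon)$ first and push $J(z',\varepsilon')$ down through the product. This isotopy preserves level curves and their surface framings.
\end{proof}

\begin{corollary}\label{cor:square}
Suppose $z_1,z_2>0$ and $z_1z_2+\varepsilon=d^2$. If $(J(z,\varepsilon),d)$ is realized, so is $(T(z_i^2,d^2),z_id)$ for $i=1,2$.
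\end{corollary}

\begin{proof}
The knot has winding number $z_1$ in $V_-\cup(\T\times I)$ and $z_2$ in $(\T\times I)\cup V_+$. Both remain solid tori after surgery, so Lemma~\ref{lem:solid} applies.
\end{proof}

\section{The Fibonacci and Pell families}\label{sec:pell}

\subsection{A sequence of handle decompositions}
Each of our three sequences satisfies $x_{k+1}=cx_k+\rho x_{k-1}$, where $(c,\rho,x_0,x_1)$ is $(1,1,0,1)$ for $F_k$, is $(3,-1,1,1)$ for $F_{2k-1}$, and is $(2,1,0,1)$ for $P_k$. Define $x_{-1}$ by the recursion, and for $k\ge0$ put
\[
\mathbf z_k=(x_{k-1},x_{k+1}),\qquad \varepsilon_k=x_k^2-x_{k-1}x_{k+1}.
\]
The recursion gives
\begin{equation}\label{eq:rec}
\varepsilon_0=-1,\qquad \varepsilon_{k+1}=-\rho\,\varepsilon_k,\qquad \mathbf z_{k+1}\times \mathbf z_k=c\,\varepsilon_k ,
\end{equation}
and therefore
\begin{equation}\label{eq:step}
\mathbf z_k-\varepsilon_{k+1}(\mathbf z_{k+1}\times \mathbf z_k)\,\mathbf z_{k+1}=\mathbf z_k+\rho c\,\mathbf z_{k+1}=\rho\,\mathbf z_{k+2}.
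\end{equation}
In particular $\mathbf z_k$ and $\mathbf z_{k+2}$ differ by an automorphism of $\Z^2$. So $\mathbf z_k$ is primitive, except for the Pell sequence and odd $k$, when it is twice a primitive class.

Let $J_k=J(\mathbf z_k,\varepsilon_k)$; its framing is $x_k^2$. Let $L_k$ be the link with $J_{k+1}$ below $J_k$.

\begin{proposition}\label{prop:links}
The two-handlebody of $L_k$ embeds in $\CP^2$ for every $k\ge0$. In particular $(J_k,x_k)$ is realized.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:pass} and \eqref{eq:step}, the handlebody does not depend on $k$, so take $k=0$.

For the sequences $F_k$ and $P_k$, the knot $J_1$ is the meridian of $V_-$ or its $(2,1)$--cable. It is thus an unknot split from the unknot $J_0=T(1,1)$, and the framings are $1$ and $0$. For the sequence $F_{2k-1}$ we have $\mathbf z_1=(1,2)$ and $\mathbf z_0=(2,1)$. These curves are isotopic to the cores of $V_-$ and $V_+$, so $L_0$ is a Hopf link with both framings $1$. One slide turns it into the same unlink.

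Adding a three-handle and a four-handle to the handlebody of this unlink gives $\CP^2$.
\end{proof}

\subsection{An intermediate slide}

\begin{proposition}\label{prop:e}
The triples {\rm(e)} are realized.
\end{proposition}

\begin{proof}
Take the Pell link $L_{2k}$ and write $\mathbf z_{2k+1}=2u$ and $\mathbf z_{2k}=v$. By \eqref{eq:rec}, $\varepsilon_{2k+1}=1$ and $u\times v=-1$. The projection of the link to $\T$ has three crossings. One is the positive crossing $o_0$ of the cable. At the other two, $o_1$ and then $o_2$, the curve $v$ passes over the two strands of the cable. These are negative by \eqref{eq:lk}. Place $o_0$ just before the strands reach $v$, so that the three crossings are the corners of a small triangle.

The oriented resolution of $o_1$ is a band sum of the two components. It turns the triangle into a bigon with corners $o_0$ and $o_2$. Their signs are opposite, so a Reidemeister move removes both. What remains is a simple closed curve on $\T$ of class
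\[
\mathbf z_{2k}+\mathbf z_{2k+1}=(P_{2k-1}+P_{2k},\,P_{2k+1}+P_{2k+2}).
\]
Sliding $J_{2k}$ over $J_{2k+1}$ along this band therefore gives a handle attached along the torus knot in (e). The two components have linking number $P_{2k}P_{2k+1}$ by \eqref{eq:lk}, so the new framing is $(P_{2k}+P_{2k+1})^2$. Now apply Proposition~\ref{prop:links}.
\end{proof}

\section{M\"obius bands, the line, and the conic}\label{sec:mob}

Let $\lambda$ be the core of $V_-$.

\begin{lemma}\label{lem:mob}
Let $n$ and $s$ be positive integers with $s$ odd, and let $\eta=\pm1$. There is a knot $K\subset S^3\sm\lambda$ of type $T(s,ns+2\eta)$, with $\lk(K,\lambda)=ns+\eta$, that is isotopic in $S^3_n(\lambda)$ to a meridian of $\lambda$.
\end{lemma}

\begin{proof}
Surgery turns $V_-$ into a solid torus $V'$ with meridian $(1,n)$. Its core $\lambda^*$ is isotopic to a meridian $\mu$ of $\lambda$. The curve $u=(s,ns+2\eta)$ on $\partial V'$ represents $2\eta[\mu]$ in $H_1(V')$, so it bounds a M\"obius band with core $\lambda^*$. Form the band sum $u\mathbin{\#}\lambda^*$ along a thin radial strip in this M\"obius band. It is a one-sided simple closed curve in the M\"obius band, and so it is isotopic to $\lambda^*$.

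Let $N$ be the surgery solid torus, a thin neighborhood of $\lambda^*$. The part of the strip inside $N$ extends to an annulus from $\lambda^*$ to a longitude of $N$ in any prescribed class. Choose this longitude to be $\mu$. Pushing across the annulus moves $u\mathbin{\#}\lambda^*$ to a band sum $K=u\mathbin{\#}\mu$ that misses $\Int N$.

Back in $S^3$, the curve $\mu$ bounds a meridian disk of $\lambda$ whose interior misses $u$ and the band. Hence $K$ has the knot type of $u$. Finally $[K]=[u]\pm[\mu]$ in $H_1(V_-\sm\lambda)$. Since $K$ generates $H_1(V')$, the sign is $-\eta$, and $\lk(K,\lambda)=ns+\eta$.
\end{proof}

\begin{proposition}\label{prop:mob}
Let $s>0$ be odd and $\eta=\pm1$. Then $(T(s,s+2),s+1)$ is realized, and so is $(J(z,1),4s+\eta)$ for $z=(2s,8s+4\eta)$.
\end{proposition}

\begin{proof}
For $n=\eta=1$, the knot of Lemma~\ref{lem:mob} is trivial in $S^3_1(\lambda)$. Lemma~\ref{lem:twist} gives the first claim.

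For the second, consider the Pell link $L_1$. Its lower component has class $(1,5)$ and framing $4$, so we may take it to be $\lambda$. Its upper component is the $(2,1)$--cable of a meridian $\mu$ of $\lambda$, with framing $1$. Apply Lemma~\ref{lem:mob} with $n=4$. An isotopy of $S^3_4(\lambda)$ carries $\mu$ to $K$, and carries the zero framing of $\mu$ to some framing $t$ of $K$, both measured in $S^3$.

A knot with framing $t$ and linking number $l$ with $\lambda$ has rational self-linking number $t-l^2/4$ in $S^3_4(\lambda)$. Isotopy preserves this number, so
\[
t-\tfrac14(4s+\eta)^2=-\tfrac14,\qquad\text{that is,}\qquad t=s(4s+2\eta).
\]
The upper component is thus carried to the $(2,2t+1)$--cable of $T(s,4s+2\eta)$, with framing $4t+1=(4s+\eta)^2$. This framed knot is $J(z,1)$. Its trace is contained in the handlebody of $L_1$, which embeds in $\CP^2$.
\end{proof}

\section{The knots $T(81,196)$ and $T(121,196)$}\label{sec:spor}

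Let $d\in\{9,11\}$. We construct a knot $Q_d$ whose trace contains that of $T(d^2,196)$, and then realize $(Q_d,d)$ by one twist. The $Q_d$ are one-bridge braids of the kind studied by Berge and Gabai~\cite{Be,Ga}. The connection between such braids and Lisca's lens spaces is explained in~\cite{BBL}.

\subsection{Two one-bridge braids}
Consider the arc $\alpha=\{(x,d^2x/196):0\le x\le14\}$ on $\partial V_-$. It meets the meridian disk $\Delta=\{x=0\}$ at the points $r_j/196$ of $\partial\Delta$, where $r_0,\dots,r_{14}$ are the residues of $jd^2$ modulo $196$:
\begin{align*}
d=9:&\quad 0,81,162,47,128,13,94,175,60,141,26,107,188,73,154;\\
d=11:&\quad 0,121,46,167,92,17,138,63,184,109,34,155,80,5,126.
\end{align*}
Join the ends of $\alpha$ by a chord $\tau$ of $\Delta$, and let $Q_d$ be $\alpha\cup\tau$ pushed into $\Int V_-$. The chord cuts $\Delta$ into a disk $A$ containing the interval $[0,r_{14}/196]$ of $\partial\Delta$ and a complementary disk $B$.

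\begin{lemma}\label{lem:bg}
The trace $X_{196d^2}(T(d^2,196))$ embeds in $X_{d^2}(Q_d)$.
\end{lemma}

\begin{proof}
Drilling $\tau$ out of $V_-$ leaves a genus two handlebody $H$ with meridian disks $A$ and $B$. We use the same letters for the dual generators of $\pi_1(H)$. Close $\alpha$ up on $\partial H$ by an arc along the tube around $\tau$. We can choose this arc to cross exactly one of $\partial A$ and $\partial B$, once, and it then crosses in the same direction as $\alpha$. Choose $A$ if $d=9$ and $B$ if $d=11$. From the lists above, the closed curve represents the cyclic word
\[
(A^3B)(A^4B)^2\quad(d=9),\qquad (AB)(A^2B)^4\quad(d=11).
\]
Since $\{A^iB,A^{i+1}B\}$ is a basis, both words are primitive. So attaching a two-handle to $H$ along the curve gives a solid torus $H'$.

Push $H$ into $\Int V_-$, so that the curve becomes $Q_d$. The rest of $V_-$ is a collar of the boundary with one one-handle, over which $Q_d$ runs once. Surgery on $Q_d$ with the framing $f$ induced by $\partial H$ attaches a two-handle to each side. On the outer side it cancels the one-handle. The result is therefore $H'$ with a collar added.

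A line of class $(196,d^2)$ disjoint from $\alpha$ meets $(A,B)$ in $(154,42)$ points if $d=9$ and in $(126,70)$ points if $d=11$. In both cases this is $14$ times the exponent vector of the word, so the line is null-homologous in $H'$. By Lemma~\ref{lem:solid} so is $(196,f)$. Hence $f=d^2$, and Lemma~\ref{lem:solid} gives the embedding.
\end{proof}

We next write $Q_d$ as a closed braid. Put $\delta_k=\sigma_1\cdots\sigma_{k-1}$. Place fourteen points evenly near $\partial\Delta$. Then $\delta_{14}$ is rotation through $1/14$ of a turn, and $\delta_k$ rotates a polygon of $k$ consecutive points in the same sense. So in $\delta_k^{-1}$ one point overtakes $k-1$ others on the inside, and the total advance of all points along the circle is zero.

The strands of $Q_d$ keep their cyclic order, except that $\tau$ overtakes, on the inside, the strands meeting $B$. There are three of these if $d=9$ and four if $d=11$. The total advance is $(14d^2+196-r_{14})/196$ turns, which is $6$ or $9$. Thus $Q_d$ is the closure of $\delta_k^{-1}\delta_{14}^t$, where
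\[
(d,k,t)=(9,4,6)\quad\text{or}\quad(11,5,9).
\]

\subsection{Removing a full twist}
Let $Q_d'$ be the closure of $\delta_k^{-1}\delta_d^{-d}\delta_{14}^t$. It is obtained from $Q_d$ by a left-handed full twist on $d$ strands. We identify it from its group.

Use Artin's action on the free group with basis $y_1,\dots,y_{14}$, where $y_i$ encircles the first $i$ punctures and $y_0=1$. The generator $\sigma_i$ sends $y_i$ to $y_{i+1}y_i^{-1}y_{i-1}$ and fixes the other $y_j$. It follows that:
\begin{itemize}
\item $\delta_k$ sends $y_i$ to $y_{i+1}y_1^{-1}$ for $i<k$, and fixes the rest;
\item $\delta_d^d$ sends $y_i$ to $y_dy_iy_d^{-1}$ for $i\le d$, and fixes the rest;
\item $\delta_{14}^t$ sends $y_i$ to $y_{i+t}y_t^{-1}$, where $y_{i+14}$ means $y_{14}y_i$.
\end{itemize}
The group of $Q'_d$ is presented by the relations $\delta_{14}^t(y_i)=\delta_d^d\delta_k(y_i)$ for $1\le i\le13$. Set
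\[
a=y_1,\quad D=y_d,\quad Y=y_t,\quad g=D^{-1}Y,\quad h=a^{-1}g,\quad E=y_{14}^{-1}D .
\]
The relations become
\[
R_i:\qquad y_{i+t}=\begin{cases}Dy_{i+1}h,&1\le i<k,\\ Dy_ig,&k\le i\le d,\\ y_iY,&d\le i\le13.\end{cases}
\]

\begin{lemma}\label{lem:nine}
The knot $Q'_9$ is trivial.
\end{lemma}

\begin{proof}
Relations $R_9$ and $R_3$ give $a=EY$ and $y_4=g^{-1}a$. For $4\le i\le7$, relations $R_i$ and $R_{i+6}$ combine to give
\begin{equation}\label{eq:nine}
y_{i-2}=Ey_i\,gY .
\end{equation}
For $i=6$ this says $gY=a^{-1}g^{-1}a$. Hence $E=aY^{-1}=gag$ and $ED=ag^{-1}$. Using \eqref{eq:nine}, $R_1$ and $R_2$ we find, in order,
\[
y_2=Eg^{-2}a,\quad y_7=DEg^{-1},\quad y_5=ag^{-1}a,\quad y_3=Eag^{-2}a,\quad y_8=DEag^{-1}.
\]
So $a$ and $g$ generate the group. Relation $R_8$ is $Ey_8g=1$, which now reads $a^2ga=1$. The group is cyclic, so the knot is trivial.
\end{proof}

\begin{lemma}\label{lem:eleven}
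The knot $Q'_{11}$ is ribbon.
\end{lemma}

\begin{proof}
Replace the generators $D$ and $y_{14}$ by $g$ and $E$. Use $R_1,R_3,R_4$ to eliminate $y_{10},y_{12},y_{13}$. Relations $R_2,R_5,R_9,R_{11},R_6$ give
\[
y_3=g^{-1}a,\quad y_5=E^{-1}g^{-1},\quad y_4=EYg,\quad y_6=EY,\quad Y=E^{-2}ag^{-1}.
\]
Then $R_{12},R_{13},R_7$ give
\[
y_7=Ey_4hY=gY,\qquad y_8=Ey_5hY=g^{-1}hY,\qquad y_2=EgYg .
\]
This leaves the generators $a,g,E$ and two relations. The first, $R_8$, is $y_3=Ey_8g$, which is equivalent to $a=gE^{-2}gEg^{-1}$. The second, $R_{10}$, is $y_5=EDy_2hg$, which is equivalent to $ag^{-2}EgE^{-2}g^3=1$. The group is therefore
\begin{equation}\label{eq:group}
\langle\, g,E\mid g^4E^{-2}gEg^{-3}EgE^{-2}\,\rangle .
\end{equation}

Now let $K_0$ be the closure of the three-braid $\sigma_2\cdot\sigma_1^{-3}\sigma_2\sigma_1^3$; up to mirroring, this is the knot $8_{20}$. The braid is a product of two conjugates of $\sigma_2$, so $K_0$ bounds a ribbon disk made of three disks and two bands. Its group has generators $y_1,y_2,y_3$ and relations $\sigma_2\sigma_1^3(y_i)=\sigma_1^3\sigma_2^{-1}(y_i)$ for $i=1,2$. With $a=y_1$, $b=y_2$ and $e=y_3b^{-1}a$, these are
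\[
e^2a^{-1}e^{-1}=b^2a^{-1}b^{-1},\qquad e=(b^2a^{-1}b^{-1})\,b^{-1}ea^{-1}b .
\]
Replace $a$ by $m=ea^{-1}$. Given the first relation, the second is equivalent to $e=b^{-1}mbm$. Replace $m$ by $C=bm$, so that $e=b^{-2}C^2$. The first relation, $eme^{-1}=b^2e^{-1}mb^{-1}$, becomes
\[
b^4C^{-2}bCb^{-3}CbC^{-2}=1 .
\]
This is the presentation \eqref{eq:group}.

Two-generator knots are prime~\cite{No}, and prime knots with isomorphic groups agree up to mirroring~\cite{Wh,GL}. So $Q'_{11}$ is $K_0$ or its mirror.
\end{proof}

\begin{proposition}\label{prop:h}
The triples {\rm(h)} are realized.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:twist}, \ref{lem:nine} and~\ref{lem:eleven}, the trace $X_{d^2}(Q_d)$ embeds in $\CP^2$ for $d=9$ and $d=11$. Apply Lemma~\ref{lem:bg}.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:trace}]
If the trace embeds, then $n$ is a square and the complement is a rational homology ball. For the converse, by Theorem~\ref{thm:agll} it suffices to realize every admissible triple.

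Case (a) is Lemma~\ref{lem:a}. For (b), take neighborhoods of Orevkov's rational curves of degrees $8$ and $16$, each of which has a single cusp, with link $T(3,22)$ and $T(6,43)$ respectively~\cite{Or,FLMN}. Cases (c), (d), (e) and (h) follow from Propositions~\ref{prop:links}, \ref{prop:mob}, \ref{prop:e} and~\ref{prop:h}, in that order.

Cases (f) and (g) follow from Corollary~\ref{cor:square}. Applied to $J_k$ with $k\ge2$, it gives $(a,b)=(x_k,x_{k+1})$. Applied to $T(s,s+2)=J((s,s+2),1)$, it gives $(a,b)=(s,s+1)$ and $(s+1,s+2)$ for all odd $s$, which completes (f). Applied to the cable in Proposition~\ref{prop:mob}, it gives both pairs in (g).
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:exotic}]
We have just realized the admissible triples. The pair $(T(2,-3),0)$ is realized by Lemma~\ref{lem:twist}, with $\lambda$ a crossing circle. Passing to mirrors gives all the disks in Theorem~\ref{thm:main}. Proposition~\ref{prop:obs} shows that no other nontrivial torus knot or degree occurs, in $\CP^2$ or in $M$. For the unknot, the correction term argument in that proof gives $d\le2$, and the degrees $0,1,2$ all occur in $\CP^2$.
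\end{proof}

\section{Examples}

\subsection{Two and three strands}
For $q>2$, the knot $T(2,-q)$ is slice in $\CP^2$ exactly when $q\in\{3,5,7,9,13\}$. For $q>3$, the knot $T(3,-q)$ is slice in $\CP^2$ exactly when $q\in\{4,5,8,11,13,17,22\}$. The sphere for $T(3,17)$ has degree $7$. It cannot be a complex curve, since $T(3,17)$ has genus $16$ and a plane septic has arithmetic genus $15$.

\subsection{The opposite chirality}
Theorem~\ref{thm:trace} fails for negative torus knots. The manifold $S^3_1(T(2,-3))=-\Sigma(2,3,7)$ bounds a rational homology ball~\cite{FS}, but $X_1(T(2,-3))$ does not embed in $\CP^2$, by Lemma~\ref{lem:mubar}.

\subsection{Locally flat disks}
Every knot with Arf invariant zero bounds a locally flat disk in $\CP^2\sm\Int B^4$~\cite{MMRS}. This includes all positive torus knots $T(p,q)$ with $p,q\ge3$ odd. By Theorem~\ref{thm:main}, none of these bounds a smooth one.

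\end{document}
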